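# The Reliability of Constant-Rate Interactive Coding over Arbitrary Noisy Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ parties who wish to simulate an interactive protocol over a network whose links are independent binary symmetric channels. A constant rate is known to be achievable on bounded-degree graphs and on rapidly mixing regular graphs, and to be impossible on the star. We determine, for every topology, the error exponent attainable at a constant rate, up to a factor $n^{\eta}$ for any fixed $\eta>0$. It equals the least number, over all links, of edge-disjoint paths of bounded length joining the ends of the link. In particular, a constant rate with an exponent polynomial in $n$ is achievable if and only if every link has polynomially many such paths. No assumption on regularity, expansion or congestion is needed. We also show that every network admits a constant rate after $O(n^{1+\eta})$ of its links are deleted, and that the hypercube and all other abelian Cayley graphs admit a constant rate. For regular graphs of mixing time $m$, we reduce the slowdown from $O(m^3\log m)$ to $O(m^2\log m)$.

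## I. Introduction

Two parties who converse over a noisy channel can protect their conversation at the cost of a constant factor in its length, although neither knows in advance what it will say. This is Schulman's coding theorem for interactive communication [1], [2]. In a network the question becomes richer. Each party talks to all its neighbors at once, and what it says next may depend on every bit it has just heard.

The star illustrates the difficulty. Suppose that the center collects one bit from each of $n$ leaves and replies with a function of all of them. If each bit is repeated a constant number of times, a constant fraction of the bits arrive wrong in every round. Going back and trying again does not help, since the next attempt is just as bad. Indeed, no constant rate is possible on the star [5]. The complete graph has the same maximal degree and carries far more traffic, yet it does admit a constant rate [4]. There, a bit need not depend on the link for which it was meant. It can be handed to a third party, pooled with other bits, and protected by a long block code.

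The topology therefore matters, and one would like to know which of its features decides the outcome. A plausible requirement is that every link can be bypassed along many short paths. It is much less clear that this is enough, because all links must be served simultaneously, their bypasses compete for capacity, and each link has only one bit to send. We show that, for error exponents polynomial in $n$, this requirement is both necessary and sufficient.

Section II formulates the problem, Section III states the results, and Section IV relates them to the literature. Section V collects some tools. Section VI introduces the routing structure on which the scheme rests. The scheme is described in Section VII and analyzed in Section VIII. The converse is proved in Section IX.

## II. Problem Formulation

### A. Protocols, Coding Schemes and Reliability

A *network* is a simple graph $G=(V,E)$ with $n$ vertices, called parties, and maximal degree $\Delta\ge1$. Its edges are called links. In each round, one bit is sent in each direction of each link. A *length-$R$ protocol* specifies for every party a function, known only to that party, that maps the bits received so far to the bits sent next.

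In the noisy network every transmitted bit is flipped independently with probability $\varepsilon$, where $0<\varepsilon<1/2$ is fixed. A *length-$N$ coding scheme* uses the noisy network for $N$ rounds. It may depend on $G$, $R$ and $\varepsilon$. At its end, each party outputs the bits it would have sent and received in the noiseless execution. The error probability of the scheme is the probability that some output is wrong, maximized over length-$R$ protocols.

Let $\mathsf P(G,R,N)$ be the least error probability of a scheme of length at most $N$. The *reliability* of $G$ at slowdown $\rho$, that is, at rate $1/\rho$, is
$$\theta(G,\rho)\triangleq\liminf_{R\to\infty}\,-\frac1R\log \mathsf P(G,R,\rho R).$$
We say that $G$ has *slowdown at most $\rho$* if $\theta(G,\rho)>0$. Our schemes are deterministic, while our converse allows shared randomness. Logarithms are to base two, and implied constants may depend on $\varepsilon$.

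### B. Detours

**Definition 1.** A *detour* of a link is a simple path joining its two ends. The link itself counts as one. We let $\lambda_\ell(G)$ be the largest $\lambda$ such that every link has $\lambda$ edge-disjoint detours of length at most $\ell$.

For example, $\lambda_2=n-1$ for the complete graph, and $\lambda_\ell=1$ for the star and every $\ell$. The definition treats each link separately. Detours of different links may overlap arbitrarily.

## III. Main Contribution

**Theorem 1.**

(a) *For every $\ell\ge1$ and $0<\eta<1$ there is a constant $\rho=\rho(\varepsilon,\ell,\eta)$ with the following property. If $\lambda_\ell(G)\ge n^\eta$, then for every $R\ge1$,*
$$\mathsf P(G,R,\rho R)\le 2^{-\lambda_\ell(G)\,n^{-\eta}R}.$$

(b) *For every network $G$ and every $\rho\ge1$, with $\ell=\lceil 64\rho(\log\rho+8)\rceil$,*
$$\theta(G,\rho)\le 2\rho\ell\log\frac1{2\varepsilon}\cdot\lambda_\ell(G).$$

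The two parts immediately give the following formula.

**Corollary 1.** *For every sequence of networks $G_n$ on $n\to\infty$ parties,*
$$\lim_{\rho\to\infty}\liminf_{n}\frac{\log(1+\theta(G_n,\rho))}{\log n}=\lim_{\ell\to\infty}\liminf_{n}\frac{\log\lambda_\ell(G_n)}{\log n}.$$
*In particular, reliability $n^{\Omega(1)}$ is achievable at a constant rate if and only if $\lambda_\ell(G_n)=n^{\Omega(1)}$ for some constant $\ell$.*

The next theorem shows that the obstruction to a constant rate is always a sparse set of links.

**Theorem 2.** *For every network $G$ and integer $k\ge1$, one can delete at most $32k\,n^{1+2/k}$ links so that the remaining network, if it has any links, satisfies $\lambda_{2k}\ge n^{1/k}$ and has slowdown $O(k^2\log(k+1))$.*

Thus a network with $n^{1+\Omega(1)}$ links admits a constant rate and reliability $n^{\Omega(1)}$ once a vanishing fraction of its links is removed. This density threshold is best possible. For any $f(n)=n^{1+o(1)}$, the usual random construction gives graphs with at least $f(n)$ links and girth tending to infinity. By Theorem 1(b), their subnetworks have bounded reliability at any fixed slowdown.

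The scheme also applies to some networks of small degree.

**Corollary 2.**

(a) *Every Cayley graph of an abelian group, in particular the hypercube, has slowdown $O(1)$.*

(b) *Let $G$ be regular with transition matrix $W$, and suppose that $|W^m(x,y)-1/n|\le 1/(2n)$ for all $x,y$. Then $G$ has slowdown $O(m^2\log(m+1))$.*

The scheme has two layers. The first reroutes all traffic onto a sparse set of links, each of which then has a whole packet to send. The packets are encoded, and the code bits are scattered over detours. This leaves few errors, but gives only a small exponent. The second layer locates the remaining errors by computing syndromes over clusters of bounded radius. Its traffic is light, so it can use almost all the available detours. A rewinding mechanism absorbs the rare failures of both layers.

## IV. Connections to the Existing Work

Rajagopalan and Schulman [3] introduced the problem and proved that every network has slowdown $O(\log(\Delta+1))$. Braverman, Efremenko, Gelles and Haeupler [5] proved a lower bound of $\Omega(\log n/\log\log n)$ for the star. Gelles and Kalai [6] proved a lower bound for the cycle in a different model, where parties may remain silent and transmitted bits are counted.

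The closest work is that of Alon, Braverman, Efremenko, Gelles and Haeupler [4]. They obtained a constant rate on the complete graph, using blocks of about $\sqrt n$ bits, and slowdown $O(m^3\log m)$ on regular graphs of mixing time $m$. Theorem 1 replaces their hypothesis by a condition that is also necessary for polynomial reliability. On the complete graph it gives reliability $n^{1-\eta}$. We take two ideas from [4]: reducing the problem to a single round by means of [3], and pooling bits so that a block code can be used. Our converse uses pointer chasing, as does [5].

Related structures have been studied for adversarial noise. Our detour systems are fractional relatives of the low-congestion cycle covers of Parter and Yogev [7]. Chuzhoy, Parter and Tan [8] showed that if all pairs of vertices are joined by $\lambda$ edge-disjoint paths of length at most $\ell$, then there are $\lambda$ spanning trees of diameter $O(\ell\log n)$ with congestion $O(\log n)$. Fischer and Parter [9] corrected messages by summing sparse-recovery sketches over such trees, at a polylogarithmic overhead, and later obtained constant overhead on the complete graph [10]. Our second layer follows their idea of summing sketches. Since we can afford neither logarithmic factors nor a dependence on the diameter, we need a different packing.

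Our graph-theoretic lemmas use greedy spanners [11], the blocking sets of Bodwin and Patel [12], and the exponential shifts of Miller, Peng and Xu [13].

## V. Preliminaries

**Definition 2.** An *exchange* is a procedure over the noisy network in which each party holds one *data bit* for each neighbor, and outputs estimates of the data bits addressed to it. It has *failure probability at most $p$* if, for all data bits and each party, the probability that some estimate of that party is wrong is at most $p$.

The following lemma is essentially from [3], in the form used in [4]. We prove it in Appendix A for completeness.

**Lemma 1 (Rewinding).** *There is an absolute constant $C$ such that the following holds. If $G$ has a $T$-round exchange with failure probability at most $2^{-s}$, where $s\ge C\log(\Delta+1)$, then $\mathsf P(G,R,CTR)\le n2^{-sR/8}$ for all $R\ge1$.*

Repeating each bit $O(s)$ times is such an exchange. In particular, every network has slowdown $O(\log(\Delta+1))$.

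**Lemma 2 (Rounding, after [14], [15]).** *Suppose that each of finitely many items has a probability distribution on finitely many options, and each option uses at most $L$ resources. Then one option per item can be chosen, from the support of its distribution, so that the load of each resource exceeds its expected load by at most $2L$.*

*Proof.* Suppose that $t>0$ of the probabilities lie strictly between $0$ and $1$. They belong to at most $t/2$ items, and fewer than $t/2$ resources are used by more than $2L$ of the corresponding options. We can therefore move these $t$ probabilities, preserving the item totals and the loads of these resources, until one of them reaches $0$ or $1$. Repeat until $t=0$. Once a resource is used by at most $2L$ fractional options, its load can grow by at most $2L$. ∎

We also use three standard facts.

- **Scheduling [16].** Given simple paths of length at most $D$, with at most $D'$ paths through each link, one message can be moved along each path in $O(D+D')$ steps, with at most one message per link per step.
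- **Moore bound.** A multigraph on $t\le n$ vertices with no cycle of length at most $2k$ has at most $2n^{1/k}t$ edges. Loops and parallel pairs count as cycles.
- **Independent sets.** A digraph with out-degrees less than $c$ has an independent set containing at least a $1/(2c)$ fraction of its vertices.

## VI. Constant Rate from Detour Systems

**Definition 3.** An *$(L,\mu)$-detour system* assigns to each link $e$ a random detour $P_e$ of length at most $L$, such that $p_{ef}\triangleq\Pr(f\in P_e)$ satisfies
$$p_{ef}\le 1/\mu\quad\text{and}\quad\sum_{e'\in E}p_{e'f}\le L\qquad\text{for all }e,f\in E.$$

The following theorem describes the first layer. It is proved in Sections VII and VIII. Here $C_0\ge20$ is a sufficiently large absolute constant.

**Theorem 3.** *Let $L\ge2$ and $B\ge C_0(L+\log(\Delta+1))$ be integers, and let $G$ have an $(L,\mu)$-detour system with $\mu\ge B^{2L+8}$. Then $G$ has an exchange of $O(L^2\log L)$ rounds with the following properties.*

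1. *Each data bit travels in at most $L$ packets, and each packet carries at most $B$ data bits.*
2. *Packet failures depend only on the noise, are independent, and have probability at most $2^{-B}$ each.*
3. *A data bit is delivered correctly if none of its packets fails.*

*In particular, $G$ has slowdown $O(L^2\log L)$.*

To apply the theorem we must bound the congestion, about which Definition 1 says nothing. We do so through the following notion.

**Definition 4.** Fix positive integers $h,\mu$. For $S\subseteq E$, a link $e\notin S$ is *$S$-deficient* if it has fewer than $\mu$ edge-disjoint detours of length at most $h$ in $G-S$. The network is *$(h,\mu)$-robust* if, for every $S$, there are at most $|S|$ $S$-deficient links.

For an $S$-deficient link $e$, let $Z_e$ be the set of links of a largest such family of detours. Then $e\in Z_e$, $|Z_e|\le h\mu$, and $Z_e$ meets every detour of $e$ of length at most $h$ in $G-S$.

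**Lemma 3.** *An $(h,\mu)$-robust network has a $(2h,\mu)$-detour system.*

*Proof.* Fix weights $w\ge0$ on the links and let $S_t=\{f:w(f)>t\}$. Let $t(e)$ be the least $t\ge0$ for which $e$ has $\mu$ edge-disjoint detours of length at most $h$ in $G-S_t$. It exists, by robustness with $S=\emptyset$. For each $t$, at most $2|S_t|$ links have $t(e)>t$. Integrating over $t$ gives $\sum_e t(e)\le 2w(E)$.

Choose $P_e$ uniformly among these $\mu$ detours. Then $p_{ef}\le1/\mu$ and
$$\sum_f w(f)\sum_e p_{ef}=\sum_e\mathbb E\,w(P_e)\le 2h\,w(E).$$
The families of distributions on detours of length at most $h$ with all $p_{ef}\le1/\mu$ form a compact convex set. By the minimax theorem, a single family satisfies this inequality for all $w$. ∎

**Lemma 4.** *Let $k\ge1$ be an integer and $h=4k\ell$. If*
$$\lambda\triangleq\lambda_\ell(G)\ge256\,\ell\,n^{1/k}(2h\mu)^{\ell+1},$$
*then $G$ is $(h,\mu)$-robust.*

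*Proof.* Fix $S$ and let $D$ be the set of $S$-deficient links. Put $p=1/(2h\mu)$ and $p'=4/(\lambda p^\ell)\le1$. Independently *keep* each link outside $S$ with probability $p$, and each link of $S$ with probability $p'$. Call the ends of the kept links of $S$ *terminals*.

Let $e\in D$. Of its $\lambda$ edge-disjoint detours of length at most $\ell$, at least $\lambda-h\mu\ge\lambda/2$ avoid $Z_e$, and these must meet $S$. Starting at a given end of $e$, follow each of them up to and including its first link in $S$. Each such segment is entirely kept with probability at least $p^\ell p'=4/\lambda$. Hence, with probability at least $1-2\exp(-2)>1/2$, both ends of $e$ have a kept segment. Independently of this, with probability at least $p(1-ph\mu)=p/2$, the link $e$ is kept and no other link of $Z_e$ is kept. Let $D'$ be the set of $e\in D$ for which both events occur. Then
$$\mathbb E|D'|\ge p|D|/4.$$

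Each $e\in D'$ lies exactly once on a walk $W_e$ between terminals that consists of fewer than $2\ell$ kept links outside $S$. Choose $D''\subseteq D'$ with $|D''|\ge|D'|/(4\ell)$ such that no member of $D''$ lies on the walk of another. View these walks as the edges of a multigraph on the terminals.

Suppose that this multigraph has a cycle of length at most $2k$ through $W_e$. The cycle gives a closed walk of length at most $h$ that uses $e$ exactly once. It therefore contains a detour of $e$ made of kept links outside $S\cup\{e\}$. This detour misses $Z_e$, which is impossible.

The Moore bound thus applies. Since the expected number of terminals is at most $2p'|S|$,
$$p|D|/4\le 4\ell\cdot2n^{1/k}\cdot2p'|S|.$$
That is, $|D|\le256\,\ell n^{1/k}p^{-\ell-1}|S|/\lambda\le|S|$. ∎

*Proof of Theorem 2.* Let $h=2k$ and $\mu=\lceil n^{1/k}\rceil$. While the current network has a set $S$ with more than $|S|$ deficient links, delete $S$ together with these links. The final network is $(h,\mu)$-robust, and so has $\lambda_{2k}\ge\mu$.

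Let $D$ be the set of all links deleted as deficient, each with its set $Z_e$ from the time of its deletion. Choose $D'\subseteq D$ with $|D'|\ge|D|/(2h\mu)$ such that $Z_e\cap D'=\{e\}$ for all $e\in D'$. Suppose that $D'$ contains a cycle of length at most $2k$, and let $e$ be a link of the cycle that was deleted earliest. The rest of the cycle was then present and outside the current $S$, so it meets $Z_e$. This is a contradiction. Hence $|D|\le 2h\mu\cdot2n^{1+1/k}\le16kn^{1+2/k}$, and at most $2|D|$ links were deleted in all.

By Lemma 3, the final network has a $(4k,\mu)$-detour system. Let $B=\lceil C_0(4k+\log n)\rceil$. If $\mu\ge B^{8k+8}$, apply Theorem 3. Otherwise $\log n<k(8k+8)\log B$, which forces $\log n=O(k^2\log(k+1))$, and repetition suffices. ∎

Corollary 2 follows from Theorem 3 by exhibiting explicit detour systems. This is done in Appendix B.

## VII. Description of the Coding Scheme

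By Lemma 1, it suffices to construct an exchange. All the structures below are fixed in advance and known to all parties.

### A. Building blocks

The first layer uses a sparse set of links, called *trunks*. In the setting of Theorem 3, let $\xi_f\in\{0,1\}$ indicate whether $f$ is a trunk, and define
$$\omega_e(P)\triangleq\Pr(P_e=P)\prod_{f\in P}(B\xi_f).$$
This weight vanishes unless $P$ consists of trunks.

**Lemma 5.** *The trunks can be chosen so that, for all links $e$ and $g$,*
$$A_e\triangleq\sum_P\omega_e(P)\ge\frac12,\qquad U_g\triangleq\sum_{e',P}\omega_{e'}(P)\sum_{f\in P}p_{fg}\le2L^2,\qquad V_g\triangleq\sum_fB\xi_fp_{fg}\le2L.$$

The second layer uses spanners and clusters. A subgraph $H$ is an *$a$-spanner* if the ends of every link of $G$ are within distance $a$ in $H$. For an integer $k\ge1$, put
$$\lambda=\lambda_\ell(G),\qquad\nu=n^{1/k},\qquad a=(10k\ell)^{3k},\qquad r=8k(a+1).$$

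**Lemma 6.** *There are $Q=\lfloor\lambda/(13k\nu^3)\rfloor$ $a$-spanners such that each link lies in at most $3k$ of them.*

**Lemma 7.** *For large $n$, there are $\chi=\lceil3\nu\ln n\rceil$ families of vertex sets, called clusters, such that:*

1. *every link has both ends in some cluster;*
2. *every cluster has a center, joined to each member by a path of length at most $r$ inside the cluster;*
3. *distinct clusters of one family are at distance greater than $2a$.*

Lemma 5 is proved in Appendix C, and Lemmas 6 and 7 in Appendix D.

### B. The first layer

There are $2L-1$ stages. An *itinerary* for a data bit on link $e$ consists of a detour $P$ made of trunks and a delay $j\in\{0,\dots,L-1\}$. The bit moves between the ends of the $i$th trunk on its way in stage $i+j$.

Suppose that $P$ is drawn with probability $\omega_e(P)/A_e$ and that $j$ is uniform. Each link has two data bits, so the expected number of bits assigned to $f$ in any one stage is at most
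$$x_f\triangleq\frac4L\sum_e\sum_{P\ni f}\omega_e(P).$$
By Lemma 2, with trunk–stage pairs as resources, we fix itineraries for which this number is at most $x_f+2L$.

In each stage, the bits assigned to each direction of $f$ are split into packets of $B$ bits, the last one padded with zeros. This gives at most $x_f/B+3\xi_f$ packets for $f$. Each packet is encoded by a binary code of length $6B$ and relative distance greater than $1/4$, which exists by the Gilbert–Varshamov bound.

Each code bit then travels along a detour of $f$. If this detour is distributed as $P_f$, the expected load of a link $g$ in the stage is at most
$$6\sum_f(x_f+3B\xi_f)p_{fg}=\frac{24}{L}U_g+18V_g\le84L.$$
By Lemma 2, we fix detours with load at most $86L$, and schedule them in $O(L)$ steps.

Each step is repeated an odd number $O(\log L)$ of times and decoded by majority, so that a hop errs with probability at most $2^{-16}/L$. At the end of the stage, each packet is decoded to the nearest codeword.

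### C. The second layer

Let
$$J=\lfloor Q/\chi\rfloor,\qquad s=\lfloor J/(32\log n)\rfloor.$$
Allot $J$ of the spanners to each family of clusters, using each spanner at most once.

Consider a cluster $\mathcal K$ and the $j$th spanner of its family. Replace every link on the paths to the center by a spanner path of length at most $a$, and take a breadth-first tree of the union. This tree $\mathcal T_{\mathcal K,j}$ contains $\mathcal K$, has depth at most $ar$, and lies within distance $a$ of $\mathcal K$. Trees that come from the same spanner are thus vertex-disjoint. Hence each link lies in at most $3k$ trees altogether.

Fix a linear map $\Lambda:\mathbb F_2^{2|E|}\to\mathbb F_2^J$ under which every nonzero vector of weight at most $2s$ has an image of weight greater than $J/4$. A random map has this property with positive probability: there are at most $n^{4s}$ such vectors, and each fails with probability at most $\exp(-J/8)$. Finally, assign each link to one cluster that contains both its ends.

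The full exchange proceeds as follows.

1. The data bits are sent by the first layer. Let $z_{\mathcal K}\in\mathbb F_2^{2|E|}$ be the error pattern on the links assigned to $\mathcal K$.
2. Each $v\in\mathcal K$ forms the vector $z_{\mathcal K,v}$ of the bits it has sent and received on these links, with zeros elsewhere. Note that $\sum_{v\in\mathcal K}z_{\mathcal K,v}=z_{\mathcal K}$.
3. For all $\mathcal K$ and $j$ in parallel, the $j$th coordinates of the vectors $\Lambda z_{\mathcal K,v}$ are summed up the tree $\mathcal T_{\mathcal K,j}$, and the sum is sent back down. All these transmissions use the first layer. They take $\Gamma=6kar$ first-layer exchanges.
4. Each $v\in\mathcal K$ now holds a word of $J$ bits. It looks for a vector of weight at most $s$ whose image under $\Lambda$ is within distance $s$ of this word. If there is one, it corrects its estimates accordingly.

## VIII. Analysis of the Coding Scheme: Proofs of Theorems 3 and 1(a)

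*Proof of Theorem 3.* The first layer has $2L-1$ stages of $O(L\log L)$ rounds each. Say that a packet fails if more than $1/8$ of its code bits meet a hop error. Different code bits use disjoint sets of channel uses. Packet failures are therefore independent, and each has probability at most $2^{6B}(2^{-16})^{6B/8}\le2^{-B}$. A packet that does not fail is decoded correctly. This proves properties 1–3.

The exchange has failure probability at most $\Delta L2^{-B}\le2^{-B/2}$, so Lemma 1 applies when $C_0\ge2C$. ∎

*Proof of Theorem 1(a).* Let $k=\lceil6/\eta\rceil$, so that $\lambda\ge n^\eta\ge\nu^6$. If $n$ is bounded in terms of $\ell$ and $\eta$, the claim follows from Lemma 1 with repetition. We may thus assume that $n$ is large.

Set $L=8k\ell$, $B=\lceil C_0(L+\log n)\rceil$ and $\mu=B^{2L+8}$. Since $\mu$ is polylogarithmic in $n$, the hypothesis of Lemma 4 holds. By Lemma 3 there is an $(L,\mu)$-detour system, so Theorem 3 provides the first layer. The full exchange takes $O(\Gamma L^2\log L)$ rounds, a bound that depends only on $\varepsilon$, $\ell$ and $\eta$.

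Suppose that at most $s/B$ packets fail in all $\Gamma+1$ first-layer exchanges together. Then at most $s$ bits are delivered wrongly, so each $z_{\mathcal K}$ has weight at most $s$. A wrong bit in step 3 affects only one tree. The word held by each $v\in\mathcal K$ is therefore within distance $s$ of $\Lambda z_{\mathcal K}$. Any second candidate in step 4 would differ from $z_{\mathcal K}$ by a nonzero vector of weight at most $2s$ whose image has weight at most $2s\le J/4$. There is no such vector, so all errors are corrected.

There are at most $(\Gamma+1)Ln^2\le n^3$ packets, and $B\ge6\log n$. The exchange thus fails with probability at most
$$(n^32^{-B})^{s/B}\le2^{-s/2}.$$
Moreover $s=\Omega\big(\lambda/(k\nu^4\log^2n)\big)$, so for large $n$,
$$s\ge\lambda/\nu^5\ge\nu\lambda n^{-\eta}\ge\nu.$$
Lemma 1 now gives error probability at most $n2^{-sR/16}\le2^{-\lambda n^{-\eta}R}$. ∎

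## IX. The Converse: A Proof of Theorem 1(b)

Take a link $uv$ that attains $\lambda_\ell(G)$. Let $Z$ be the set of links of a largest family of its edge-disjoint detours of length at most $\ell$. Then $uv\in Z$, $|Z|\le\ell\lambda_\ell(G)$, and the distance from $u$ to $v$ in $G-Z$ exceeds $\ell$.

The channel can be realized by replacing each bit with a fresh uniform bit with probability $2\varepsilon$. Let $N=\lfloor\rho R\rfloor$. With probability $(2\varepsilon)^{2|Z|N}$, all bits sent on $Z$ are replaced. Conditioned on this event, a coding scheme is a randomized scheme over the noiseless network $G-Z$. We give a distribution on protocols for which every deterministic $N$-round scheme over $G-Z$ errs with probability at least $1/2$. It follows that
$$\mathsf P(G,R,\rho R)\ge\tfrac12(2\varepsilon)^{2|Z|\rho R}$$
for all large $R$, which is the claim.

The ends $u$ and $v$ may have large degrees, and could try to hide the delay by sending their answers to many possible questions in advance. We prevent this by making each answer depend on all the neighbors of the answering party.

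### A. The hard protocol

Let $K=2\lceil2\log\rho\rceil+30$ and $q=2^{-K/2}$. Then $\ell\ge16\rho K$, $K\le32\rho$ and $q\le2^{-15}\rho^{-2}$. For $R\ge24K$, let $M=2\lfloor R/(6K)\rfloor$, so that $3KM\le R\le4KM$.

A *node* is a string of fewer than $M$ blocks of $K$ bits. It is *owned* by $u$ if the number of blocks is even, and by $v$ otherwise. For $x\in\{u,v\}$, let $d_x=\deg(x)-1$. For every node $\alpha$ owned by $x$:

- each of the $d_x$ neighbors of $x$ other than $u,v$ holds a block, and together these blocks form $y_x(\alpha)\in\{0,1\}^{Kd_x}$;
- $x$ holds a block $X_x(\alpha,z)$ for each $z\in\{0,1\}^{Kd_x}$.

All these inputs are uniform and independent. Define $F(\alpha)=X_x(\alpha,y_x(\alpha))$. The *true nodes* $\alpha_0,\dots,\alpha_{M-1}$ are given by taking $\alpha_0$ empty and $\alpha_{i+1}=(\alpha_i,F(\alpha_i))$.

The protocol has $M$ phases of $3K$ rounds. In phase $i$, the neighbors of the owner $x$ of $\alpha_i$ send it $y_x(\alpha_i)$. Then $x$ sends $F(\alpha_i)$ to all its neighbors, and the other end of $uv$ forwards this block to its own neighbors. All remaining bits are zero. In a correct simulation, both $u$ and $v$ output every $F(\alpha_i)$.

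### B. Exposure times

Fix a deterministic scheme over $G-Z$. Let $\Pi^x_t$ be the bits sent and received by $x$ in the first $t$ rounds. There are at most $2d_xt$ of them. By the rectangle property of transcripts, $X_x$ is independent of the other inputs given $\Pi^x_t$.

Order the nodes by length, breaking ties arbitrarily. For $\alpha$ owned by $x$, let $\mathcal F^\alpha_t$ be generated by all inputs other than $X_x$, by $\Pi^x_t$, and by the values of $F$ at the earlier nodes owned by $x$. Let $\pi^\alpha_t$ be the conditional law of $F(\alpha)$ given $\mathcal F^\alpha_t$. The *exposure time* of $\alpha$ is
$$\tau(\alpha)\triangleq\min\{t\le N:\pi^\alpha_t(F(\alpha))>q\},$$
or $\infty$ if there is no such $t$. Since $\pi_0^\alpha$ is uniform, $\tau(\alpha)\ge1$. By the rectangle property, the event $\{\tau(\alpha)\le t\}$ is determined by $X_x$, $y_x$ and $\Pi^x_t$.

**Lemma 8.** $\sum_\alpha\Pr(\tau(\alpha)<\infty)\le14N$.

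*Proof.* By the *deficiency* of a distribution we mean its divergence from the uniform one, in nats. The deficiency of a distribution $\pi$ on $1/p_0$ points is $\sum_b\phi(\pi(b))$, where $\phi(p)=p\ln(p/p_0)-p+p_0$ is convex and nonnegative.

For $p_0=2^{-K}$, we have $\phi(p)\ge p$ whenever $p>q$. Let $t_b$ be the first time at which the martingale $\pi^\alpha_t(b)$ exceeds $q$. By optional stopping,
$$\Pr(\tau(\alpha)<\infty)=\sum_b\mathbb E\big[\pi^\alpha_{t_b}(b);\,t_b\le N\big]\le\sum_b\mathbb E\,\phi(\pi^\alpha_N(b)).$$
Sum this over the nodes owned by $x$. By the chain rule, the sum of the right-hand sides is the expected deficiency of the vector of all their $F$-values, given $y_x$ and $\Pi^x_N$. It suffices to bound this by $7N$. It is zero if $d_x=0$, so let $d=d_x\ge1$.

Condition on $\Pi^x_N$. Then $X_x$ and $y_x$ are independent. Let $D_X$ and $D_y$ be their deficiencies. Each has expectation at most $2dN\ln2$. Call $(\alpha,z)$ *popular* if $y_x(\alpha)=z$ has conditional probability greater than $2^{-Kd/2}$.

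By the formula for $\phi$ and superadditivity of deficiency, the expected number of nodes $\alpha$ for which $(\alpha,y_x(\alpha))$ is popular is at most
$$\frac{D_y}{\frac12Kd\ln2-1}\le\frac{4D_y}{Kd\ln2}.$$
Each such node adds at most $K\ln2$ to the deficiency of the vector.

The other $F$-values are entries of $X_x$ at a random set of positions. This set is independent of $X_x$ and contains each position with probability at most $2^{-Kd/2}\le1/d$. The deficiency of a set of entries is at most the sum of their conditional deficiencies given all earlier entries of $X_x$, and these conditional deficiencies sum to $D_X$ over the whole table. The expected contribution of these entries is thus at most $D_X/d$.

In total we get $\mathbb E(4D_y+D_X)/d\le10N\ln2<7N$. ∎

Call a true node $\gamma$ *early* if $\tau(\gamma)<\infty$ and $\tau(\gamma)<\tau(\alpha)+\ell$ for some prefix $\alpha$ of $\gamma$ with the other owner.

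**Lemma 9.** *Every node $\gamma$ is true and early with probability at most $q\Pr(\tau(\gamma)<\infty)$.*

*Proof.* By symmetry, let $u$ own $\gamma$. The distance from $u$ to $v$ exceeds $\ell$, so the transcript of $u$ through round $t+\ell$ is determined by $\Pi^v_t$ and the inputs other than $X_v$. Hence $\sigma=\max\{\tau(\gamma)-\ell,0\}$ is a stopping time of $(\mathcal F^\alpha_t)_t$ for every $\alpha$ owned by $v$.

For each prefix $\alpha$ of $\gamma$ owned by $v$, let $b_\alpha$ be the block that follows it in $\gamma$. Let $\mathcal A_\alpha$ be the event that $\sigma<\infty$ and $\alpha$ is the shortest such prefix with $\pi^\alpha_\sigma(b_\alpha)\le q$. These events are disjoint, and $\mathcal A_\alpha\in\mathcal F^\alpha_\sigma$.

If $\gamma$ is true and early, then $F(\alpha)=b_\alpha$ for all these prefixes, and $\sigma<\tau(\alpha)$ for at least one of them. Thus some $\mathcal A_\alpha$ occurs. The probability in question is therefore at most
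$$\sum_\alpha\Pr(\mathcal A_\alpha,\ F(\alpha)=b_\alpha)\le q\sum_\alpha\Pr(\mathcal A_\alpha)\le q\Pr(\sigma<\infty).\qquad∎$$

### C. Completing the proof

Call a true node *good* if it has a finite exposure time and is not early. Suppose that $j\ge1$ of the $M/2$ pairs $(\alpha_{2i},\alpha_{2i+1})$ consist of good nodes. These $2j$ nodes have alternating owners, so their exposure times increase by at least $\ell$ at each step. Hence
$$j\le N/\ell\le4\rho KM/\ell\le M/4.$$
In every execution, then, at least $M/4$ true nodes are not good.

By Lemmas 8 and 9, the expected number of early nodes is at most $14qN$. Next, let $\hat b_i$ be the value of $F(\alpha_i)$ output by the end of $uv$ that does not own $\alpha_i$. For a node $\alpha$ with $i$ blocks, both $\hat b_i$ and the event $\{\alpha_i=\alpha\}$ are $\mathcal F^\alpha_N$-measurable. If $\hat b_i=F(\alpha)$ and $\tau(\alpha)=\infty$, then $\pi^\alpha_N(\hat b_i)\le q$. Summing over $\alpha$ gives
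$$\Pr\big(\hat b_i=F(\alpha_i),\ \tau(\alpha_i)=\infty\big)\le q.$$

In a successful simulation, each true node that is not good is either early, or unexposed and output correctly. By Markov's inequality, the success probability is at most
$$\frac{14qN+qM}{M/4}\le4q(56\rho K+1)<\frac12.\qquad∎$$

## X. Concluding Remarks

On the polynomial scale, the reliability of a network at a constant rate is governed by one local quantity, the number of short edge-disjoint detours of its worst link. Competition between the detours of different links has no effect on this scale.

Our characterization does not cover the weaker requirement of a merely positive reliability. There, polynomially many detours are sufficient but not necessary, as bounded-degree graphs and the hypercube show, and an exact criterion remains open. We have also made no attempt at computational efficiency, or at optimizing the constant in Theorem 1(a).

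## Appendix A: Proof of Lemma 1

By [2], there is a ternary tree code over a constant alphabet, say of $c_0$-bit symbols, with the following property. If two input sequences of length $t$ first differ at position $i$, their encodings differ in at least half of the positions $i,\dots,t$.

Extend the protocol with zeros beyond round $R$. Each party keeps a stack, initially empty. Its $j$th entry records the bits the party supposedly sends in round $j$ and receives in round $j-1$. There are $4R$ steps. In each step, a party does the following.

1. It decodes the symbols received so far from each neighbor to a nearest tree-code word. This gives an estimate of the length of the neighbor's stack, and of the bits in that stack addressed to the party.
2. If no estimated stack is shorter than its own, and all its entries agree with what the protocol prescribes given the estimates, it pushes the next prescribed entry. Otherwise it pops.
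3. It sends each neighbor the next tree-code symbol for "push 0", "push 1" or "pop", using $c_0$ exchanges.

At the end, each party reads its output from its first $R+1$ entries.

Let $l_v$ be the length of the stack of $v$, let $c_v$ be the length of its longest correct prefix, and let $\Phi_v=2c_v-l_v\le c_v$. Each step changes $\Phi_v$ by $\pm1$, and all stack lengths have the same parity. Suppose that $v$ decodes correctly and yet $\Phi_v$ decreases. We claim that some neighbor $u$ had $\Phi_u\le\Phi_v-2$ before the step.

- If $v$ pushes, its entry $c_v+1$ is wrong although it is as prescribed. So some neighbor has $c_u\le c_v-1$. Also $l_u\ge l_v$, and the claim follows.
- If $v$ pops, its stack was entirely correct, so $\Phi_v=l_v$. Either some $l_u<l_v$, and then $l_u\le l_v-2$ by parity, or some neighbor has a wrong entry among its first $l_v-1$. In both cases $\Phi_u\le c_u\le l_v-2$.

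By induction on $t$, for every $v$ there is a sequence $v_1,\dots,v_t=v$, with consecutive parties equal or adjacent, such that after step $t$,
$$\Phi_v\ge t-2\,\big|\{i:v_i\text{ decodes wrongly in step }i\}\big|.$$
A wrong output implies $\Phi_v\le R$ after step $4R$, and hence a sequence with at least $R$ wrong decodings.

If $v_t$ decodes wrongly in step $t$, there is a nonempty interval $[i,t-1]$ such that $v_t$ received a wrong symbol in at least a quarter of its steps. Mark the last wrong decoding $t$ on the sequence. Then mark the last one at a time at most $i$, and continue in this way. The resulting intervals are disjoint and have total length at least $R$. So there are at least $R/4$ distinct steps in which the party at the next marked time received a wrong symbol.

There are at most $n(\Delta+1)^{4R}4^{4R}$ choices of the sequence, the marks and these steps. Each step uses fresh noise, so the error probability is at most
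$$n\,(4\Delta+4)^{4R}(c_02^{-s})^{R/4}\le n2^{-sR/8}$$
when $C$ is large enough. ∎

## Appendix B: Proof of Corollary 2

Let $d$ be the degree. In both parts we orient each link, choose a random walk between its ends, and erase loops to obtain a detour.

(a) For the link from $x$ to $x+g$, choose a uniform generator $g'$ and take the walk
$$x,\quad x+g',\quad x+g'+g,\quad x+g.$$
Fix one of the three steps and a directed link. The step traverses this link with probability at most $1/d$, and the sum of these probabilities over all $(x,g)$ is $1$. This gives a $(6,d/6)$-detour system. Theorem 3 applies with $B=O(\log d)$ when $d$ is large enough. For bounded $d$, repetition suffices.

(b) Let $t=2m+1$. For the link from $u$ to $v$, take a $t$-step random walk from $u$, conditioned to end at $v$. The assumed bound on $W^m$ also holds for all higher powers. Step $i$ traverses the directed link $(x,y)$ with probability
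$$\frac{W^{i-1}(u,x)\,W^{t-i}(y,v)}{d\,W^t(u,v)}\le\frac3d,$$
because one of $i-1$ and $t-i$ is at least $m$. Since $W$ is symmetric, the sum of the left-hand side over all ordered adjacent pairs $(u,v)$ is at most $2nW^t(x,y)\le3$. This gives an $(L,d/L)$-detour system with $L=6t$.

Let $B=\lceil C_0(L+\log(d+1))\rceil$. If $d/L\ge B^{2L+8}$, apply Theorem 3. Otherwise $\log(d+1)=O(m\log(m+1))$, and repetition suffices. ∎

## Appendix C: Proof of Lemma 5

Let the $\xi_f$ be independent Bernoulli$(1/B)$ variables. Then $\mathbb E\,\omega_e(P)=\Pr(P_e=P)$, so
$$\mathbb EA_e=1,\qquad\mathbb EU_g=\sum_{e,f}p_{ef}p_{fg}\le L^2,\qquad\mathbb EV_g\le L.$$

Changing one variable $\xi_{f'}$ changes $A_e$ by at most $B^Lp_{ef'}$, and $V_g$ by at most $Bp_{f'g}$. It changes $U_g$ by at most
$$B^L\sum_e\mathbb E\Big[\mathbb 1(f'\in P_e)\sum_{f\in P_e}p_{fg}\Big].$$
This last quantity is at most $B^LL^2/\mu$, and its sum over $f'$ is at most $B^LL^3$. In all three cases, the sum of the squared changes is at most $B^{2L}L^5/\mu\le B^{-3}$. By McDiarmid's bounded-differences inequality, each of $A_e$, $U_g$ and $V_g$ deviates from its mean by more than $1/2$ with probability at most $2\exp(-B^3/2)$.

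Each of these events depends only on variables within distance $2L$ of its link in the line graph. It is therefore independent of the collection of all but at most $3(2\Delta)^{4L}\le2^{B^2}$ of the events. Since $4\cdot2^{B^2}\cdot2\exp(-B^3/2)<1$, the Lovász local lemma gives a choice of $\xi$ that avoids them all. ∎

## Appendix D: Proofs of Lemmas 6 and 7

*Proof of Lemma 6.* We first show that for any positive weights $w$ there is an $a$-spanner $H$ with
$$w(H)\le13k\nu^2w(E)/\lambda.\tag{1}$$

For $0\le j\le3k$, let $t_j=\nu^jw(E)/n^3$, and let $G_j$ consist of the links of weight at most $t_j$. Then $G_{3k}=G$ and $w(G_0)\le w(E)/n\le w(E)/\lambda$. We build an $a_j$-spanner $H_j$ of $G_j$, where $a_j=(10k\ell)^j$, starting with $H_0=G_0$.

Call a link of $G_{j+1}$ *open* if its ends are at distance greater than $\ell$ in $G_j$. Let $S$ be the set of links outside $G_j$, so that $|S|\le w(E)/t_j$. All $\lambda$ short detours of an open link meet $S$. Hence each of its ends is within $G_j$-distance $\ell$ of ends of $\lambda$ distinct links of $S$.

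Let $X$ be a maximal set of ends of open links with pairwise $G_j$-distances greater than $2\ell$. No vertex is within distance $\ell$ of two members of $X$, so $\lambda|X|\le2|S|$. Map each end of an open link to a member of $X$ within $G_j$-distance $2\ell$. The open links become the edges of a multigraph on $X$. Choose a maximal set of these edges with no cycle of length at most $2k$, and add the corresponding links to $H_j$ to form $H_{j+1}$. By the Moore bound, the added weight is at most
$$2\nu|X|\,t_{j+1}\le4\nu^2w(E)/\lambda.$$

The ends of an open link are now joined by at most $2k-1$ added links and at most $2k$ paths of length at most $4\ell$ in $G_j$. Their distance in $H_{j+1}$ is at most $2k+8k\ell a_j\le a_{j+1}$. For the other links of $G_{j+1}$, it is at most $\ell a_j$. Thus $H=H_{3k}$ is an $a$-spanner satisfying (1).

Now choose $Q$ spanners in succession by (1), giving weight $\nu^i$ to a link that lies in $i$ earlier spanners. Each choice multiplies the total weight by at most $1+13k\nu^3/\lambda$. The final total is at most $3|E|\le n^3=\nu^{3k}$, so no link is used more than $3k$ times. ∎

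*Proof of Lemma 7.* We use the shifts of [13]. To generate one family, draw independent exponential variables $\delta_x$, $x\in V$, of rate $\beta=\ln\nu/(2a+2)$. The *score* of $x$ at $v$ is $\delta_x-\mathrm{dist}(x,v)$. Let $\mathcal K_x$ consist of the vertices at which the score of $x$ exceeds all other scores by more than $2a$. The clusters are the nonempty sets $\mathcal K_x$.

A step toward $x$ raises the score of $x$ by one, and every other score by at most one. So $\mathcal K_x$ contains the shortest paths from its members to $x$. Comparing with the score of $v$ at $v$ shows that these paths have length at most $\delta_x$. The difference of two scores changes by at most two along a link, so distinct clusters are at distance greater than $2a$.

By memorylessness, the top score at a given vertex leads by more than $2a+2$ with probability at least $\exp(-\beta(2a+2))=1/\nu$. In that case the vertex and all its neighbors lie in one cluster. Generate $\chi$ independent families. The probability that some link is never covered is at most $n^2\cdot n^{-3}$. The probability that some $\delta_x$ exceeds $r$ is at most $\chi n\cdot n^{-4}$. For large $n$, the sum of these bounds is less than one. ∎

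## References

[1] L. J. Schulman, "Communication on noisy channels: A coding theorem for computation," FOCS, 1992.

[2] L. J. Schulman, "Coding for interactive communication," *IEEE Trans. Inf. Theory*, 1996.

[3] S. Rajagopalan and L. J. Schulman, "A coding theorem for distributed computation," STOC, 1994.

[4] N. Alon, M. Braverman, K. Efremenko, R. Gelles and B. Haeupler, "Reliable communication over highly connected noisy networks," PODC, 2016; *Distributed Computing*, 2019.

[5] M. Braverman, K. Efremenko, R. Gelles and B. Haeupler, "Constant-rate coding for multiparty interactive communication is impossible," STOC, 2016.

[6] R. Gelles and Y. T. Kalai, "Constant-rate interactive coding is impossible, even in constant-degree networks," ITCS, 2017.

[7] M. Parter and E. Yogev, "Low congestion cycle covers and their applications," SODA, 2019.

[8] J. Chuzhoy, M. Parter and Z. Tan, "On packing low-diameter spanning trees," ICALP, 2020.

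[9] O. Fischer and M. Parter, "Distributed CONGEST algorithms against mobile adversaries," PODC, 2023.

[10] O. Fischer and M. Parter, "All-to-all communication with mobile edge adversary: Almost linearly more faults, for free," arXiv:2505.05735, 2025.

[11] I. Althöfer, G. Das, D. Dobkin, D. Joseph and J. Soares, "On sparse spanners of weighted graphs," *Discrete Comput. Geom.*, 1993.

[12] G. Bodwin and S. Patel, "A trivial yet optimal solution to vertex fault tolerant spanners," PODC, 2019.

[13] G. L. Miller, R. Peng and S. C. Xu, "Parallel graph decompositions using random shifts," SPAA, 2013.

[14] J. Beck and T. Fiala, "'Integer-making' theorems," *Discrete Appl. Math.*, 1981.

[15] R. M. Karp, F. T. Leighton, R. L. Rivest, C. D. Thompson, U. V. Vazirani and V. V. Vazirani, "Global wire routing in two-dimensional arrays," *Algorithmica*, 1987.

[16] F. T. Leighton, B. M. Maggs and S. B. Rao, "Packet routing and job-shop scheduling in O(congestion + dilation) steps," *Combinatorica*, 1994.
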